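\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\s}{\mathfrak{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\linspan}{span}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
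\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Simplices without dimension constraints]{Congruent simplices in large sets without dimension constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37A44, 11B30. Secondary: 05D10, 11E12}
\keywords{Density Ramsey theory, lattice simplices, multiple recurrence, Kneser neighbours}

\begin{abstract}
Magyar proved that a subset of $\bZ^r$ with positive density contains a congruent copy of every large dilate of a lattice $p$-simplex, up to a fixed integer factor, provided that $r>2p+4$. We remove the dependence of $r$ on $p$. For integer dilates the theorem holds for every simplex in $\bZ^r$, full-dimensional ones included, as soon as $r\geq5$, and it fails for every simplex when $r\leq4$. For $r\geq8$ it holds for all ratios $\sqrt m$ which are not ruled out by arithmetic. The copies occur with the optimal density.
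\end{abstract}
\maketitle

\section{Introduction}

A set $E\subset\bZ^r$ will be called \emph{large} if its \emph{upper Banach density}
\[
d^*(E)=\lim_{N\to\infty}\ \max_{x\in\bZ^r}\frac{|E\cap(x+[1,N]^r)|}{N^r}
\]
is positive. A \emph{$p$-simplex} is a set of $p+1\geq2$ affinely independent points, and a \emph{copy} of a subset of $\bR^r$ is its image under a Euclidean isometry. By the theorem of Furstenberg and Katznelson \cite{FK}, a large set contains a copy of \emph{some} dilate of any finite $F\subset\bZ^r$. This paper is about the problem of prescribing the dilation.

The model result is due to Bourgain \cite{Bo}, who extended a theorem of Furstenberg, Katznelson and Weiss \cite{FKW} on distances: if $p<r$, then a measurable subset of $\bR^r$ with positive upper density contains copies of all sufficiently large dilates of a given $p$-simplex. In $\bZ^r$ one must allow an extra integer factor, since $E$ may be a subgroup. Magyar showed that if $F\subset\bZ^r$ is a $p$-simplex and $E$ is large, then for some integer $n$ the set $E$ contains a copy of $n\sqrt m\,F$ for all large integers $m$. His hypotheses are $r\geq5$ when $p=1$ \cite{M2}, and
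\begin{equation}\label{MagyarRange}
r>2p+4
\end{equation}
when $p\geq2$ \cite{M3}. Later work has treated trees \cite{Bu,LM1}, products of simplices \cite{LM2} and quantitative bounds \cite{LMP}. In all results on simplices that we know of, $r$ exceeds $2p$.

There is a reason for this. The known arguments fix a face of the simplex and average over the remaining vertex. The expected number of lattice points which complete a given face to a copy of $\sqrt m\,F$ has order $m^{r/2-p}$, so for $r<2p$ a typical face leaves nothing to average over.

Bj\"orklund and Fish \cite{BF} drew attention to the restriction \eqref{MagyarRange}, and proved an embedding theorem which is free from it, at the price of moving different points by different maps. It controls the volumes of simplices. Together with Cullman \cite{BCF}, they went on to control simplices up to the action of $\mathrm{SL}_r(\bZ)$. Both arguments rest on shears, and so they say nothing about Euclidean shape. We show here that the restriction can be removed from Magyar's theorem itself.

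\subsection{Main combinatorial result}

In low codimension some ratios must be excluded, because $n\sqrt m\,F$ may have no copy in $\bZ^r$ for any $n$.

\begin{definition}
Let $F\subset\bZ^r$ be a $p$-simplex. A positive integer $m$ is \emph{admissible} if $\bQ^r$ contains a copy of $\sqrt m\,F$. We let $\mathscr{M}(F)$ be the set of all admissible integers if $r\geq8$ or $p=r$, and the set of perfect squares otherwise.
\end{definition}

Squares are always admissible, and every $m$ is admissible if $r\geq p+3$ or $4\mid r$ (see Subsection \ref{subsec:forms}).

\begin{theorem}\label{ThmComb}
Let $r\geq5$ and let $F\subset\bZ^r$ be a $p$-simplex, where $1\leq p\leq r$. For every $\eps>0$ there is a positive integer $n=n(F,\eps)$ with the following property. For every $E\subset\bZ^r$ and all $m\in\mathscr{M}(F)$ beyond a threshold depending on $E$, there is a copy $F'\subset\bZ^r$ of $n\sqrt m\,F$ such that
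\[
d^*\big(\{x\in\bZ^r : x+F'\subset E\}\big)>d^*(E)^{p+1}-\eps.
\]
In particular, taking $\eps=\delta^{p+1}$, every set with $d^*(E)\geq\delta>0$ contains a copy of $n\sqrt m\,F$ for all large $m\in\mathscr{M}(F)$, where $n$ depends only on $F$ and $\delta$.
\end{theorem}

For instance, a large subset of $\bZ^8$ contains, for every large $m$, points $x,x+w_1,\ldots,x+w_8$ with $w_1,\ldots,w_8$ pairwise orthogonal of length $n\sqrt m$. For this pattern \eqref{MagyarRange} asks for $21$ dimensions. Note also that the theorem includes the case $p=r$, which is excluded in \cite{Bo}.

The bound $r\geq5$ cannot be lowered, so for integer dilates we get a complete answer.

\begin{corollary}\label{CorSharp}
For a simplex $F\subset\bZ^r$, the following are equivalent.
\begin{itemize}
\item[(i)] For every large set $E\subset\bZ^r$ there is an integer $n\geq1$ such that $E$ contains a copy of $nkF$ for every integer $k\geq1$.
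\item[(ii)] $r\geq5$.
\end{itemize}
\end{corollary}

\begin{proof}
If $r\geq5$, apply Theorem \ref{ThmComb} to the squares and absorb the threshold into $n$.

For $r\leq4$ we use the familiar fact that a sum of four squares is divisible by $8$ only if all the squares are even. Write $\|\cdot\|$ for the distance to the nearest integer. Pick $\alpha$ such that $(2^j\alpha)_{j\geq0}$ is dense modulo $1$, and consider the large set
\[
E=\{x\in\bZ^r : \|\alpha x_i\|<1/10\ \text{for all } i\}.
\]
Given $n$, let $t$ be the length of an edge of $2nF$, and choose $j$ so that $2^j\alpha$ lies in $(\frac{2}{5t},\frac1{2t})$ modulo $1$. Every $x\in\bZ^r$ of length $2^jt$ has the form $2^jx'$ with $x'\in\bZ^r$, and some coordinate of $x'$ satisfies $t/2\leq|x_i'|\leq t$. Then $\|\alpha x_i\|>1/5$, so $x\notin E-E$. Hence $E$ contains no copy of $2^{j+1}nF$.
\end{proof}

\begin{remark}
Our $n$ depends on $F$, and unlike \cite{M3} we make no attempt to bound it. We do not settle the case of general admissible $m$ when $5\leq r\leq7$ and $p<r$.
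\end{remark}

\subsection{Main dynamical results}

If $\Lambda$ is a free abelian group, a \emph{$\Lambda$-space} is a probability space with a measure-preserving action of $\Lambda$. Ergodicity is never assumed. We write $w.B$ and $w.f$ for the translates of a set $B$ and a function $f$ by $w\in\Lambda$. Theorem \ref{ThmComb} is the combinatorial form of the following recurrence theorem.

\begin{theorem}\label{ThmDyn}
Let $r\geq5$, let $F\subset\bZ^r$ be a $p$-simplex and let $\eps>0$. There is a positive integer $n$ such that for every $\bZ^r$-space $(X,\mu)$, every measurable $B\subset X$ and all sufficiently large $m\in\mathscr{M}(F)$, some copy $F'\subset\bZ^r$ of $n\sqrt m\,F$ satisfies
\[
\mu\Big(\bigcap_{v\in F'}v.B\Big)>\mu(B)^{p+1}-\eps.
\]
\end{theorem}

Bernoulli shifts show that $\mu(B)^{p+1}$ is optimal.

We make no attempt to count all copies of $n\sqrt m\,F$. Instead, the two factors in the dilation are given different tasks. The factor $\sqrt m$ is only used to decorrelate \emph{pairs} of points. The factor $n$ clears the denominators of a fixed finite family of rational copies of $F$, which overlap so much that pair correlations control the correlations of order $p+1$. The existence of such a family is our second main result. By a \emph{Euclidean $\bQ$-space} we mean a finite-dimensional vector space $U$ over $\bQ$ with a positive definite $\bQ$-valued inner product. A \emph{random isometry} is a random element of its orthogonal group $O(U)$ which takes finitely many values.

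\begin{theorem}\label{ThmPairs}
Let $U$ be a Euclidean $\bQ$-space of dimension $d\geq4$, let $\{0=v_0,v_1,\ldots,v_p\}\subset U$ be a $p$-simplex and let $\eps>0$. There exist a lattice $\Lambda\subset U$, a finite set $D\subset\Lambda\setminus\{0\}$, a number $\eta>0$ and a random isometry $u$ with all $uv_i\in\Lambda$, such that the following holds. Let $(\Omega,\nu)$ be a $\Lambda$-space, let $\varphi,g:\Omega\to[0,1]$ be measurable with $g$ invariant, and put $f=\varphi-g$. If
\begin{equation}\label{decorr}
|\langle w.f,f\rangle|\leq\eta\quad\text{for all } w\in D,
\end{equation}
then
\[
\Big|\,\bE\int_\Omega\prod_{i=0}^p(uv_i).\varphi\,d\nu-\int_\Omega\varphi g^p\,d\nu\,\Big|<\eps.
\]
\end{theorem}

For $p<d$ this is a finite version of the iterated spherical averaging in \cite{Bo}. For $p=d$ no vertex can be moved continuously on its own. We move an edge instead, and the Cauchy--Schwarz inequality then produces many tetrahedra, which must all be handled by one and the same random isometry. As $O(U)$ is not amenable, there are no F\o lner sets to provide it. We construct it from Kneser's neighbouring lattices \cite{Kn} at many primes $\ell$. Each prime gives a gain of order $1/\ell$, and the sum of these gains diverges.

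\subsection{Organization of the paper}
Section \ref{sec:prel} collects facts about quadratic forms and exponential sums. Theorem \ref{ThmPairs} is proved in Section \ref{sec:pairs}, using random isometries which are built in Section \ref{sec:neighbours}. Pair correlations are treated in Section \ref{sec:similarities}. Sections \ref{sec:dyn} and \ref{sec:comb} contain the proofs of Theorems \ref{ThmDyn} and \ref{ThmComb}.

\section{Preliminaries}\label{sec:prel}

We write $\e(t)=e^{2\pi it}$, $\bT=\bR/\bZ$, and $\|\theta\|$ for the distance from $\theta\in\bR^k$ to $\bZ^k$. The letter $\ell$ always denotes a prime.

\subsection{Rational quadratic forms}\label{subsec:forms}

For a Euclidean $\bQ$-space $U$, let $U(m)$ be the same space with the inner product multiplied by $m$. Embeddings are linear and isometric, and $\bQ^k$ carries the standard inner product. A \emph{lattice} is the $\bZ$-span of a basis. It is \emph{integral} if all inner products in it are integers. Besides Witt's cancellation theorem and the Hasse--Minkowski theorem, we use the following classical facts; see \cite[Chapter IV]{Se} and \cite[\S\S81--82, 91--92, 103]{OM}.

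\begin{itemize}
\item[(Q1)] If $\dim U\geq4$, every positive rational is the squared length of a vector in $U$. By induction, a Euclidean $\bQ$-space of dimension $k$ embeds in every one of dimension at least $k+3$.
\item[(Q2)] $\bQ^4(m)\cong\bQ^4$, through multiplication by a quaternion of norm $m$.
\item[(Q3)] A Euclidean $\bQ$-plane has infinitely many rotations. If $U$ has a unit vector, then its unit vectors form one $O(U)$-orbit, which is dense in the real unit sphere.
\item[(Q4)] The integral lattices in $U$ with a given determinant form finitely many $O(U)$-orbits, and they have finite stabilizers.
\item[(Q5)] For every $k$ there is an $N$ such that every finitely generated subgroup of $\bQ^k$ with integral inner products can be moved into $N^{-1}\bZ^k$ by an element of $O(\bQ^k)$. Indeed, such a subgroup lies in a maximal lattice, and the maximal lattices form one genus, hence finitely many orbits.
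\item[(Q6)] A lattice $L$ is determined by its completions $L_\ell=L\otimes\bZ_\ell$, and finitely many of these can be changed at will. For odd $\ell$, any two self-dual $\bZ_\ell$-lattices in the same quadratic space over $\bQ_\ell$ are isometric.
\end{itemize}

\subsection{Spectral measures}
If $B$ is a measurable set in a $\bZ^r$-space $(X,\mu)$, its \emph{spectral measure} $\sigma_B$ is the measure on $\bT^r$ with $\mu(B\cap w.B)=\int\e(\xi\cdot w)\,d\sigma_B(\xi)$ for all $w \in \bZ^r$. Its total mass is at most $1$. If $g$ is the conditional expectation of $\chi_B$ on the $n\bZ^r$-invariant sets, then by the spectral theorem
\begin{equation}\label{spectral}
\langle w.(\chi_B-g),\chi_B-g\rangle=\int_{\{n\xi\neq0\}}\e(\xi\cdot w)\,d\sigma_B(\xi).
\end{equation}

\subsection{Sums of four squares}
For a positive integer $t$, let
\[
S_t=\{x\in\bZ^4:|x|^2=t\},\qquad W_t(\theta)=\frac1{|S_t|}\sum_{x\in S_t}\e(\theta\cdot x).
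\]
If $4\nmid t$, then $|S_t|\geq8t$ by Jacobi's formula. We need the following outcome of Kloosterman's form of the circle method, which is the four-dimensional case of the approximation formula in \cite{M1}. For every $\kappa>0$, uniformly in $\theta\in\bR^4$,
\begin{equation}\label{Kloosterman}
\sum_{x\in S_t}\e(\theta\cdot x)=\pi^2t\sum_{q\leq\sqrt t}\ \sum_{h\in\bZ^4}K(q,h)\,\psi(q\theta-h)\,J\big(\sqrt t(\theta-h/q)\big)+O_\kappa(t^{3/4+\kappa}).
\end{equation}
Here $\psi$ is a fixed bump function supported in $(-\frac12,\frac12)^4$ and equal to $1$ near $0$. The function $J$ is the Fourier transform of the uniform probability measure on the unit sphere, so that $|J(\zeta)|\ll(1+|\zeta|)^{-3/2}$. Finally,
\[
K(q,h)=q^{-4}\sum_{a\in(\bZ/q\bZ)^\times}\ \sum_{x\in(\bZ/q\bZ)^4}\e\Big(\frac{a(|x|^2-t)+h\cdot x}{q}\Big),
\]
and if $q=2^jq_1$ with $q_1$ odd, then $|K(q,h)|\ll_\kappa q^{-3/2+\kappa}\,2^{j/2}\gcd(q_1,t)^{1/2}$.

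\begin{lemma}[Large exponential sums]\label{LemmaWeyl}
For every $\eps>0$ there is a positive integer $H$ such that if $4\nmid t$ and $|W_t(\theta)|>\eps$, then $\|H\theta\|\leq H^2/\sqrt t$.
\end{lemma}

\begin{proof}
Since $H$ may be replaced by a multiple, we can assume that $t$ is large. Sorting $q$ by the divisor $2^j\gcd(q_1,t)$, we see that
\[
\sum_{q\geq T}\max_h|K(q,h)|\ll_\kappa t^\kappa T^{-1/4}\quad\text{for all } T\geq1.
\]
For each $q$ at most one $h$ contributes to \eqref{Kloosterman}. Hence the terms with $q>t^{1/10}$ or $|\theta-h/q|>t^{-1/4}$ contribute $o(1)$ to the double sum. In the remaining terms $h/q$ is one and the same point $\beta$, because two distinct such points would be at distance at least $t^{-1/5}$. If there are no remaining terms, then $W_t(\theta)=o(1)$. Otherwise, let $s$ be the order of $\beta$ in $\bT^4$. The double sum equals
\[
\s(\beta)J\big(\sqrt t(\theta-\beta)\big)+o(1),\quad\text{where}\quad \s(\beta)=\sum_{q\,:\,s\mid q}K(q,q\beta).
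\]
Let $\beta_\ell$ be the $\ell$-primary part of $\beta$, and let $\ell^k$ be its order. By the Chinese remainder theorem $\s(\beta)=\prod_\ell\s_\ell(\beta_\ell)$, where
\[
\s_\ell(\beta_\ell)=\sum_{j\geq k}K(\ell^j,\ell^j\beta_\ell)=\lim_{j\to\infty}\ell^{-3j}\sum_{\substack{x\bmod\ell^j\\|x|^2\equiv t}}\e(\beta_\ell\cdot x).
\]
The second expression gives $|\s_\ell(\beta_\ell)|\leq\s_\ell(0)$. The bound for Gauss sums gives $|K(q,h)|\leq\phi(q)/q^2$ for odd $q$, where $\phi$ is Euler's function, and $|K(q,h)|\leq4/q$ in general. Thus $|\s_\ell(\beta_\ell)|\leq8\ell^{-k}$, and $\s_\ell(0)\geq1-1/\ell$ for odd $\ell$. Since $4\nmid t$, Hensel's lemma gives $\s_2(0)\geq8^{-3}$. It follows that $|\s(\beta)|/\s(0)\ll\ell^{-k}$ for every prime power $\ell^k$ dividing $s$.

Taking $\theta=0$ shows that $\s(0)=|S_t|/(\pi^2t)+o(1)\gg1$. Therefore
\[
W_t(\theta)=\frac{\s(\beta)}{\s(0)}\,J\big(\sqrt t(\theta-\beta)\big)+o(1).
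\]
If $|W_t(\theta)|>\eps$, then both $s$ and $\sqrt t\,|\theta-\beta|$ are bounded in terms of $\eps$, and we can take $H$ to be a large factorial.
\end{proof}

\section{Proof of Theorem \ref{ThmPairs}}\label{sec:pairs}

A \emph{flag} in $U$ will mean a pair of linear subspaces $\Pi\subset P$ of dimensions $2$ and $3$. We deduce Theorem \ref{ThmPairs} from the next proposition, which is proved in Section \ref{sec:neighbours}. It is obvious for a single flag. The point is that one random isometry serves many flags.

\begin{proposition}[Simultaneous flexibility]\label{PropFlex}
Let $\dim U\geq4$. For every finite set of flags in $U$ and every $\eps>0$, there is a random isometry $\alpha$ such that for each flag $\Pi\subset P$ in the set,
\[
\bP\big(\alpha'|_P=\alpha|_P\big)\leq\eps,
\]
where $\alpha'$ is a conditionally independent copy of $\alpha$ given $\alpha|_\Pi$.
\end{proposition}

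Fix a large integer $N$ and put $\eta=1/N$. The random isometries below are chosen without reference to $\Omega$, so only finitely many vectors of $U$ are ever used to translate a function. We let $\Lambda$ be a lattice which contains them, and $D$ the set of their non-zero differences. Since $|f|\leq1$, assumption \eqref{decorr} gives
\begin{equation}\label{basic}
\bE\langle z.f,z'.f\rangle\leq\bP(z=z')+1/N
\end{equation}
for any two random vectors $z,z'$ occurring in the argument.

\subsection{Tetrahedra}

\begin{lemma}\label{LemmaTetra}
For every finite set of $3$-simplices in $U$ there is a random isometry $\beta$ such that, for each simplex $(y_0,y_1,y_2,y_3)$ in the set and all measurable $f_0,f_1,f_2:\Omega\to[-1,1]$,
\[
\Big|\,\bE\int_\Omega\big((\beta y_3).f\big)\prod_{i=0}^2(\beta y_i).f_i\,d\nu\,\Big|\leq(2/N)^{1/2}.
\]
\end{lemma}

\begin{proof}
As $\nu$ is invariant, we may translate each simplex so that $y_0=0$. Take $\beta$ from Proposition \ref{PropFlex}, with error $1/N$, for the flags $\Pi=\linspan(y_1,y_2)\subset\linspan(y_1,y_2,y_3)$. The product over $i\leq2$ depends only on $\beta|_\Pi$. By the Cauchy--Schwarz inequality, the square of the left-hand side is at most
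\[
\bE\,\big\|\bE\big[(\beta y_3).f\,\big|\,\beta|_\Pi\big]\big\|_{L^2}^2=\bE\langle(\beta y_3).f,(\beta'y_3).f\rangle,
\]
and this is at most $2/N$ by \eqref{basic}.
\end{proof}

\subsection{Moving one vertex at a time}

For $1\leq k\leq\min(p,d-1)$, choose a plane $C_k$ which is orthogonal to $v_1,\ldots,v_{k-1}$ but not to $v_k$. Let $u_k$ be uniformly distributed on $N$ distinct rotations of $C_k$, extended by the identity on $C_k^\perp$. Then $u_k$ fixes $v_0,\ldots,v_{k-1}$, and $u_kv_k$ takes $N$ distinct values. We set
\[
u=u_0u_1\cdots u_{\min(p,d-1)},
\]
with independent factors. Here $u_0$ is the identity if $p<d$, and is chosen below if $p=d$. Since $g$ is invariant, the difference that we must estimate equals $T_1+\dots+T_p$, where
\[
T_k=\bE\int_\Omega g^{p-k}\,\big((uv_k).f\big)\prod_{i<k}(uv_i).\varphi\,d\nu.
\]
Let $k\leq d-1$, and condition on all factors of $u$ except $u_k$. The points $uv_i$ with $i<k$ are then fixed, while $uv_k$ is uniform on $N$ points. By the Cauchy--Schwarz inequality and \eqref{basic},
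\[
|T_k|\leq(2/N)^{1/2},
\]
whatever the law of $u_0$. For large $N$ this proves the theorem when $p<d$.

\subsection{Moving the last edge}

Let $p=d$. It remains to choose $u_0$ so that $T_d$ is small. Write $\kappa=u_1\cdots u_{d-2}$, $\rho=u_{d-1}$ and $C=C_{d-1}=\{v_1,\ldots,v_{d-2}\}^\perp$. For an ordered pair of points put $\Psi(y,z)=(y.\varphi)(z.f)$, and let $I=(v_{d-1},v_d)$. Let $\rho',\rho''$ be independent copies of $\rho$. As $\rho$ fixes $v_0,\ldots,v_{d-2}$, the Cauchy--Schwarz inequality gives
\[
T_d^2\leq S:=\bE\big\langle\Psi(u_0\kappa\rho I),\Psi(u_0\kappa\rho'I)\big\rangle.
\]
Write $v_{d-1}=a+z$ and $v_d=b+z'$ with $a,b\in C$ and $z,z'\in C^\perp$. The vectors $a$ and $b$ form a basis of $C$.

\medskip
\noindent\emph{Case 1: $z\neq z'$.} If $\rho\neq\rho'$, then $\rho-\rho'$ is invertible on $C$, so $(\rho-\rho')v_{d-1}$ and $(\rho-\rho')v_d$ span $C$. Moreover $\rho v_d-\rho v_{d-1}\notin C$. Hence $\kappa\rho I$ and $\kappa\rho'I$ together form a $3$-simplex. Let $u_0$ be given by Lemma \ref{LemmaTetra} for all these simplices. Then $S\leq1/N+(2/N)^{1/2}$.

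\medskip
\noindent\emph{Case 2: $z=z'$.} Now the four points are coplanar, and a second step is needed. (For a regular simplex this happens for every ordering of the vertices.) Take $\alpha$ from Proposition \ref{PropFlex}, with error $1/N$, for all the flags
\[
\Pi=\kappa\linspan\big(\rho(b-a),v_1\big)\ \subset\ P=\kappa(C+\bQ v_1).
\]
Put $u_0=\beta\alpha$, with an independent $\beta$ to be chosen, and let $x=\rho v_{d-1}$. By the invariance of $\nu$,
\[
S=\bE\big\langle\Psi(\beta\alpha\kappa(\rho I-x)),\Psi(\beta\alpha\kappa(\rho'I-x))\big\rangle.
\]
The first entry depends only on $\beta,\kappa,\rho$ and $\alpha|_\Pi$. Conditioning on these, we get
\begin{equation}\label{secondCS}
S^2\leq\bE\big\langle\Psi(\beta I'),\Psi(\beta I'')\big\rangle,\qquad I'=\alpha\kappa(\rho'I-x),\quad I''=\alpha'\kappa(\rho''I-x),
\end{equation}
where $\alpha'$ is a conditionally independent copy of $\alpha$ given $\kappa$, $\rho$ and $\alpha|_\Pi$.

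We claim that $I'$ and $I''$ form a $3$-simplex with probability at least $1-5/N$. They lie in the planes $\alpha\kappa C$ and $\alpha'\kappa C$, both of which contain the line $Y=\bQ\,\alpha\kappa\rho(b-a)$. If these planes coincide, then $\alpha^{-1}\alpha'$ preserves $P$ and fixes $\Pi$ pointwise. Its restriction to $P$ is then the identity or the reflection in $\Pi$. The first event has probability at most $1/N$, and by the Cauchy--Schwarz inequality the second is no more likely than the first. So with probability at least $1-5/N$, the two planes meet exactly in $Y$ and the rotations $\rho,\rho',\rho''$ are distinct.

In that event, the lines through $\rho I$, $\rho'I$ and $\rho''I$ are three distinct tangents to a circle of positive radius, centred at $z$, in the plane $z+C$. Three such tangents never share a point, even at infinity. Hence the lines through $I'$ and $I''$ meet $Y$ in different points of its projective closure. Any common point of these two lines, finite or not, would lie on $Y$. So they are skew, which proves the claim.

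Let $\beta$ be given by Lemma \ref{LemmaTetra} for all $3$-simplices which arise in this way. By \eqref{secondCS}, $S^2\leq5/N+(2/N)^{1/2}$.

\medskip
In both cases $T_d\to0$ as $N\to\infty$, and the theorem follows. \qed

\section{Neighbouring lattices and random isometries}\label{sec:neighbours}

The aim of this section is to prove Proposition \ref{PropFlex}. We begin with the local statement behind it.

Let $\ell\equiv1\pmod 4$ and $d\geq4$, and equip $\bQ_\ell^d$ with the standard bilinear form and basis $e_1,\ldots,e_d$. Two self-dual $\bZ_\ell$-lattices are \emph{neighbours}, written $L_1\sim L_2$, if $L_1/(L_1\cap L_2)$ is an $\bF_\ell$-vector space of dimension at most $2$. This relation is reflexive. It is also symmetric, because $L_1/(L_1\cap L_2)$ is dual to $(L_1+L_2)/L_1\cong L_2/(L_1\cap L_2)$. For $L'\sim\bZ_\ell^d$ and $k=2,3$, put
\[
n_k(L')=|\{L_1\sim L' : e_1,\ldots,e_k\in L_1\}|.
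\]
Clearly $1\leq n_3(L')\leq n_2(L')$.

\begin{lemma}[The gain at one prime]\label{LemmaLocal}
There is a constant $c=c(d)>0$ such that the average of $n_3(L')/n_2(L')$ over all $L'\sim\bZ_\ell^d$ is at most $1-c/\ell$.
\end{lemma}

\subsection{Proof of Proposition \ref{PropFlex} assuming Lemma \ref{LemmaLocal}}

Fix an integral lattice $L\subset U$. For each of the given flags, choose an orthogonal basis of $U$ inside $L$ whose first two vectors span $\Pi$ and whose first three span $P$. Let $N_0$ be $8$ times the product of the squared lengths of all these vectors. If $\ell\equiv1\pmod{N_0}$, these squared lengths are squares in $\bZ_\ell^\times$ by quadratic reciprocity. So each of the bases can be rescaled to an orthonormal basis of $L_\ell$, and Lemma \ref{LemmaLocal} applies to $L_\ell$ and each flag. Let $\cP$ be a finite set of such primes. \emph{No implied constant below depends on $\cP$.}

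Let $\cL$ be the set of integral lattices in $U$ with the same determinant as $L$. For $L_1,L_2\in\cL$, write $L_1\sim L_2$ if their completions are neighbours at all $\ell\in\cP$ and equal at all other primes. This relation is symmetric and $O(U)$-invariant. By (Q6), the neighbours of a lattice are obtained by choosing a local neighbour freely at each $\ell\in\cP$, and their number $Z$ is the same for all lattices in $\cL$.

By (Q4) there is an $L_*\in\cL$ which is isometric to $\gg Z$ of the neighbours of $L$. Let $\alpha$ be uniformly distributed on the finite set
\[
\cU=\{u\in O(U):u^{-1}L_*\sim L\},
\]
and put $L'=\alpha^{-1}L_*$. Then $|\cU|\gg Z$, and the law of $L'$ is bounded by a constant times the uniform law on the neighbours of $L$.

Now fix one of the flags. Let $N_\Pi$ and $N_P$ be the numbers of elements of $\cU$ which agree with $\alpha$ on $\Pi$ and on $P$ respectively. The probability that we must bound is $\bE[N_P/N_\Pi]$.

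If $\alpha h\in\cU$ and $h$ fixes $P$ pointwise, then $hL\sim L'$ and $hL\supset L\cap P$. Hence
\begin{equation}\label{upperNP}
N_P\leq|\Aut(L)|\prod_{\ell\in\cP}n_3(L'_\ell).
\end{equation}

For a bound in the other direction we enlarge $\cU$. The lattices in $\cL$ which contain $L\cap\Pi$ form finitely many orbits under the pointwise stabilizer of $\Pi$ in $O(U)$. This follows from (Q4), since $L\cap\Pi$ has only finitely many isometric embeddings in any given lattice. Let $L^1,\ldots,L^s$ represent these orbits, and put
\[
\cU^+=\{u\in O(U):u^{-1}L_*\sim L^j\ \text{for some } j\}.
\]
Then $|\cU^+|\leq sZ|\Aut(L_*)|\ll|\cU|$. Let $N^+$ be the number of elements of $\cU^+$ which agree with $\alpha$ on $\Pi$. Grouping the elements of $\cU$ by their restrictions to $\Pi$, we find
\begin{equation}\label{compare}
\bE[N^+/N_\Pi]\leq|\cU^+|/|\cU|\ll1.
\end{equation}
There are $\prod_\ell n_2(L'_\ell)$ neighbours of $L'$ which contain $L\cap\Pi$. Each of them has the form $hL^j$ with $h$ fixing $\Pi$ pointwise. Then $(\alpha h)^{-1}L_*=h^{-1}L'\sim L^j$, so $\alpha h\in\cU^+$. A given $h$ arises from at most $s$ neighbours, and thus
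\begin{equation}\label{lowerNplus}
N^+\geq\frac1s\prod_{\ell\in\cP}n_2(L'_\ell).
\end{equation}

Under the uniform law on the neighbours of $L$, the completions at different primes are independent. So \eqref{upperNP}, \eqref{lowerNplus} and Lemma \ref{LemmaLocal} give $\bE[N_P/N^+]\ll\prod_\ell(1-c/\ell)$. Since $N_P\leq N_\Pi$, the Cauchy--Schwarz inequality and \eqref{compare} yield
\[
\bE\Big[\frac{N_P}{N_\Pi}\Big]\leq\bE\Big[\Big(\frac{N_P}{N^+}\Big)^{1/2}\Big(\frac{N^+}{N_\Pi}\Big)^{1/2}\Big]\ll\prod_{\ell\in\cP}\Big(1-\frac c\ell\Big)^{1/2}.
\]
By Dirichlet's theorem, the sum of $1/\ell$ over $\ell\equiv1\pmod{N_0}$ diverges. For a large enough $\cP$, the left-hand side is therefore at most $\eps$ for all the given flags. \qed

\subsection{Proof of Lemma \ref{LemmaLocal}}

Write $L=\bZ_\ell^d$, and use bars for images in $\bar L=L/\ell L$. Let $\bar\Pi=\linspan(\bar e_1,\bar e_2)$ and $\bar P=\linspan(\bar e_1,\bar e_2,\bar e_3)$. Implied constants depend only on $d$. We show that $L$ has $\ll\ell^{2d-6}$ neighbours, and that $\gg\ell^{2d-7}$ of them have $n_3=1$ and $n_2\geq2$. This implies the lemma.

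\subsubsection{Counting all neighbours}
Let $L'\sim L$, and let $V\subset\bar L$ be the image of $\ell L'$. It is totally isotropic, of dimension $k=\dim L'/(L\cap L')\leq2$. Since $L'$ is self-dual,
\begin{equation}\label{intersection}
L\cap L'=\{x\in L:\bar x\perp V\}.
\end{equation}
Fix $x_1,\ldots,x_k\in L$ lifting a basis of $V$. Then $L'$ is generated by $L\cap L'$ and vectors $x_i/\ell+y_i$ with $y_i\in L$. By \eqref{intersection}, it is determined by $V$ and the matrix $(y_i\cdot x_j)$ modulo $\ell$. The integrality of $L'$ determines the symmetric part of this matrix, so at most $\ell^{k(k-1)/2}$ neighbours have a given $V$. The space $\bar L$ has $\ll\ell^{d-2}$ isotropic lines and $\ll\ell^{2d-7}$ totally isotropic planes. As $d\geq4$, there are $\ll\ell^{2d-6}$ neighbours.

\subsubsection{A criterion for $n_3=1$}
Suppose that $\dim V=2$ and $V\cap\bar P^\perp=0$, and let $L_1\sim L'$ contain $e_1,e_2,e_3$. If $x\in L'\cap L_1$, then $x\cdot e_i\in\bZ_\ell$ for $i\leq3$. The image of $\ell x$ therefore lies in $V\cap\bar P^\perp$, and so $x\in L$. Thus $L'\cap L_1\subset L'\cap L$. These groups have index at most $\ell^2$ and exactly $\ell^2$ in $L'$, so they are equal. By \eqref{intersection}, $L_1$ contains the preimage in $L$ of $V^\perp+\bar P=\bar L$. Hence $L_1=L$, and $n_3(L')=1$.

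\subsubsection{Many neighbours with $n_3=1$ and $n_2\geq2$}
Since $-1$ is a square in $\bF_\ell$, there are $\gg\ell^{d-4}$ isotropic vectors $\bar x\in\bar\Pi^\perp$ with $\bar x\cdot\bar e_3=1$. For each of them use Hensel's lemma to choose a hyperbolic pair $x,x^*\in L$, orthogonal to $e_1$ and $e_2$, with $x$ lifting $\bar x$.

The space $\{\bar x,\bar x^*\}^\perp$ is the orthogonal sum of the hyperbolic plane $\bar\Pi$ and a space of dimension $d-4$. On $\bar\Pi\setminus\{0\}$ the quadratic form takes every value at least $\ell-1$ times. So $\{\bar x,\bar x^*\}^\perp$ contains at least $\ell^{d-4}$ isotropic lines $\bF_\ell\bar y$ with $\bar y\notin\bar\Pi^\perp$. The plane $V=\linspan(\bar x,\bar y)$ satisfies $V\cap\bar\Pi^\perp=\bF_\ell\bar x$. We thus obtain $\gg\ell^{2d-8}$ distinct planes $V$, all with $V\cap\bar P^\perp=0$.

For each of them, lift $\bar y$ to a hyperbolic pair $y,y^*\in L$ orthogonal to $x,x^*$. Let $L_0$ be the orthogonal complement of these four vectors in $L$, and put
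\begin{align*}
L(j)&=\linspan_{\bZ_\ell}\Big(x,\ x^*+\frac j\ell\,y,\ y,\ y^*-\frac j\ell\,x\Big)\oplus L_0,\qquad j=1,\ldots,\ell-1,\\
L^\dagger&=\linspan_{\bZ_\ell}\Big(\frac x\ell,\ \ell x^*,\ y,\ y^*\Big)\oplus L_0.
\end{align*}
In each line the four vectors form two orthogonal hyperbolic pairs, so these lattices are self-dual. Each $L(j)$ is a neighbour of $L$ with plane $V$, so $n_3(L(j))=1$. The $L(j)$ are distinct, because $(x^*+jy/\ell)\cdot(y^*-j'x/\ell)=(j-j')/\ell$.

The lattice $L^\dagger$ differs from $L$ and contains $e_1$ and $e_2$. It also contains $L_0$, $x$, $y$, $y^*-jx/\ell$ and $\ell(x^*+jy/\ell)$, so $L^\dagger\sim L(j)$. Hence $n_2(L(j))\geq2$. We have found $\gg\ell^{2d-7}$ neighbours of the required kind. \qed

\section{Random similarities and pair correlations}\label{sec:similarities}

We now construct the maps which will produce the hypothesis \eqref{decorr}. This is the only step which needs five coordinates. For a Euclidean $\bQ$-space $U$, let $\mathscr{M}_r(U)$ be the set of positive integers $m$ such that $U(m)$ embeds in $\bQ^r$. Whether $m$ belongs to this set depends only on its squarefree part.

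\begin{proposition}[Decorrelating pairs]\label{PropSim}
Let $r\geq5$, and let $U$ be a Euclidean $\bQ$-space in which $\bQ^4$ embeds. Let $\Lambda\subset U$ be a lattice, let $D\subset\Lambda\setminus\{0\}$ be finite and let $\eta>0$. There are positive integers $n_0$ and $H_0$ and, for each $m\in\mathscr{M}_r(U)$, a random homomorphism $M_m:\Lambda\to\bZ^r$ with finitely many values, such that $|M_mw|=n_0\sqrt m\,|w|$ for all $w\in\Lambda$ and
\[
\limsup_{m\to\infty}|\bE\,\e(\xi\cdot M_mw)|\leq\eta
\]
for all $w\in D$ and all $\xi=(\xi_1,\ldots,\xi_r)\in\bT^r$ with $H_0\xi_2\neq0$.
\end{proposition}

The squarefree part of $m$ is produced by a random quaternion, and the square part by a random reflection. The next lemma is what we need about the reflection.

\begin{lemma}[Non-concentration]\label{LemmaNC}
Let $\eps>0$, and let $b$ be uniform on $S_t$ with $t$ odd. There are $\varrho>0$ and positive integers $H_2,t_0$, depending only on $\eps$, such that for every $\zeta\in\bT^4$ with $H_2\zeta_1\neq0$,
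\begin{itemize}
\item[(a)] $\sup_{c\in\bT}\bP(\|\zeta\cdot b-c\|\leq\varrho)\leq\eps$ for all $t$ large enough in terms of $\zeta$;
\item[(b)] $\sup_{c\in\bT}\bP(\zeta\cdot b=c)\leq\eps$ for all $t\geq t_0$.
\end{itemize}
\end{lemma}

\subsection{Proof of Proposition \ref{PropSim} assuming Lemma \ref{LemmaNC}}

By (Q3), there is an orthogonal decomposition $U=\bQ^4\oplus U'$ in which every $w=(w_1,w')\in D$ has $w_1\neq0$. We identify $\bZ^4$ with the quaternions with integer coefficients.

Write $m\in\mathscr{M}_r(U)$ as $m=k^2s$ with $s$ squarefree. By (Q2) and Witt cancellation, there is a linear map $\iota_s:U'\to\bQ^{r-4}$ which multiplies lengths by $\sqrt s$. Fix an integral lattice $\Lambda'\subset U'$. By (Q5) we can arrange that $\iota_s(N\Lambda')\subset\bZ^{r-4}$, with $N$ independent of $s$. Dilating $\Lambda$ and $D$ by an integer only changes $n_0$, so we may assume that $\Lambda\subset\bZ^4\oplus N\Lambda'$.

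Let $q$ be a large odd integer, to be chosen. Let $a\in S_{q^2s}$ and $b\in S_{2qk-1}$ be independent and uniform, and put $y=(1,b,0,\ldots,0)\in\bZ^r$. As $|y|^2=2qk$, the integer matrix
\[
R=qk\,\mathrm{Id}-yy^{\mathsf T}
\]
is $qk$ times a reflection. Define
\[
M_m(w_1,w')=R\big(aw_1,\,q\,\iota_s(w')\big).
\]
This map multiplies lengths by $q^2\sqrt m$, so $n_0=q^2$.

Let $w\in D$ and $\xi\in\bT^r$, and let $\theta\in\bT^4$ consist of the first four coordinates of $R^{\mathsf T}\xi$. We have $\theta\cdot(aw_1)=(\theta\overline{w_1})\cdot a$, where the bar is quaternion conjugation. Averaging first over $a$, we get
\[
|\bE\,\e(\xi\cdot M_mw)|\leq\bE\,|W_{q^2s}(\theta\overline{w_1})|.
\]
Take $H$ from Lemma \ref{LemmaWeyl} for $\eta/2$. If $|W_{q^2s}(\theta\overline{w_1})|>\eta/2$, then $\|H\theta\overline{w_1}\|\leq H^2/(q\sqrt s)$. Multiplying on the right by $w_1$, and then by an integer, we obtain
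\begin{equation}\label{badevent}
\|H_1\theta_1\|\leq\frac{C_1}{q\sqrt s},
\end{equation}
where $H_1=H\prod_{w\in D}|w_1|^2$ and $C_1$ depend only on $D$ and $\eta$. It suffices to show that the probability of \eqref{badevent} has upper limit at most $\eta/2$.

The first column of $R$ is $(qk-1,-b,0,\ldots,0)$, which is affine in $b$. Thus
\[
H_1\theta_1=H_1(qk-1)\xi_1-\zeta\cdot b,\qquad\zeta=H_1(\xi_2,\xi_3,\xi_4,\xi_5).
\]
Take $\varrho,H_2,t_0$ from Lemma \ref{LemmaNC} for $\eta/2$. Choose $q\geq\max(t_0,C_1/\varrho)$ and put $H_0=H_1H_2$. Suppose that $H_0\xi_2\neq0$. Every sequence $m\to\infty$ has a subsequence along which either $k\to\infty$, or $k$ is constant and $s\to\infty$. In the first case part (a) of the lemma applies. In the second case the law of $\theta_1$ is fixed, so the probability of \eqref{badevent} tends to $\bP(H_1\theta_1=0)$, and part (b) applies. \qed

\subsection{Proof of Lemma \ref{LemmaNC}}

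Let $N\geq6/\eps$ be an integer, and take $H$ from Lemma \ref{LemmaWeyl} for $1/N$. Put $\varrho=1/(2N)$, $H_2=H\cdot N!$ and $t_0=H^4N^2$. If $H_2\zeta_1\neq0$, then the order of $H\zeta_1$ in $\bT$ is infinite or greater than $N$.

For large $t$, Lemma \ref{LemmaWeyl} therefore gives $|W_t(j\zeta)|\leq1/N$ for $0<|j|<N$. The Fej\'er kernel $\sum_{|j|<N}(1-|j|/N)\e(jx)$ is non-negative, and is at least $N/3$ when $\|x\|\leq\varrho$. Its expected value at $x=\zeta\cdot b-c$ is at most $2$. This proves (a).

For (b), note that
\[
\bP(\zeta\cdot b=c)=\lim_{J\to\infty}\frac1J\sum_{j=1}^JW_t(j\zeta)\,\e(-jc).
\]
A term has modulus at most $1/N$ unless $\|jH\zeta_1\|\leq H^2/\sqrt t$. The set of such $j$ has density at most $2H^2/\sqrt t+1/N\leq3/N$. So the limit is at most $4/N$. \qed

\section{Proof of Theorem \ref{ThmDyn}}\label{sec:dyn}

We first prove a version in which the simplex lies in an auxiliary space.

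\begin{theorem}\label{ThmMainDyn}
Let $r\geq5$, let $U$ be a Euclidean $\bQ$-space in which $\bQ^4$ embeds, and let $F\subset U$ be a $p$-simplex. Then the conclusion of Theorem \ref{ThmDyn} holds with $\mathscr{M}_r(U)$ in place of $\mathscr{M}(F)$.
\end{theorem}

\begin{proof}
We may assume that $0\in F$. Take $\Lambda,D,\eta,u$ from Theorem \ref{ThmPairs}, and then $n_0,H_0,M_m$ from Proposition \ref{PropSim}, applied with $\eta/3$.

To deal with the exceptional frequencies we adapt the haystack argument of \cite[Section 3]{BF}. Fix an integer $J\geq3r/\eta$. By (Q3) there are $\gamma_1,\ldots,\gamma_J\in O(\bQ^r)$ such that any $r$ of the vectors $\gamma_je_2$ are linearly independent. Choose an integer $c\geq1$ such that all the matrices $c\gamma_j$ are integral. Put $y_j=c\gamma_je_2$, let $\Delta\geq1$ be a common multiple of the determinants of all $r$-element subsets of $\{y_1,\ldots,y_J\}$, and define
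\[
n_j=(H_0\Delta)^j,\qquad A_j=\{\xi\in\bT^r:H_0n_j\,\xi\cdot y_j=0,\ n_j\xi\neq0\},\qquad 1\leq j\leq J.
\]
If $\xi$ lies in $A_{j_1},\ldots,A_{j_r}$ with $j_1<\dots<j_r$, then $\Delta H_0n_{j_r}\xi=0$, so $\xi\notin A_j$ for all $j>j_r$. Hence no point lies in more than $r$ of the sets $A_j$. We let $n=cn_0n_J$, which depends only on $r$, $U$, $F$ and $\eps$.

Now let $(X,\mu)$ and $B$ be given. There is an index $j$ with $\sigma_B(A_j)\leq r/J\leq\eta/3$. Let $\varphi=\chi_B$, let $g$ be its conditional expectation on the $n_j\bZ^r$-invariant sets, and let $f=\varphi-g$. For $m\in\mathscr{M}_r(U)$, let $\Omega_m$ be the product of $(X,\mu)$ with the finite probability space of values $M$ of $M_m$. It is a $\Lambda$-space under
\[
w.(x,M)=\big((n_jc\gamma_jMw).x,\,M\big).
\]
We regard $\varphi,g,f$ as functions on $\Omega_m$. Then $g$ is invariant, and by \eqref{spectral},
\[
\langle w.f,f\rangle_{L^2(\Omega_m)}=\int_{\{n_j\xi\neq0\}}\bE\,\e\big(n_j(c\gamma_j)^{\mathsf T}\xi\cdot M_mw\big)\,d\sigma_B(\xi).
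\]
The second coordinate of $n_j(c\gamma_j)^{\mathsf T}\xi$ is $n_j\xi\cdot y_j$. So Proposition \ref{PropSim} applies to the integrand outside $A_j$, and Fatou's lemma gives
\[
\limsup_{m\to\infty}|\langle w.f,f\rangle_{L^2(\Omega_m)}|\leq2\eta/3\quad\text{for all } w\in D.
\]
Thus \eqref{decorr} holds for all large $m$. By Theorem \ref{ThmPairs}, there are values of $u$ and $M$ for which $F'=n_jc\gamma_jMuF\subset\bZ^r$ satisfies
\[
\mu\Big(\bigcap_{v\in F'}v.B\Big)>\int_X\chi_B\,g^p\,d\mu-\eps=\int_Xg^{p+1}\,d\mu-\eps\geq\mu(B)^{p+1}-\eps.
\]
The set $F'$ is a copy of $cn_0n_j\sqrt m\,F$. Applying this with $(n_J/n_j)^2m$ in place of $m$, we get a copy of $n\sqrt m\,F$.
\end{proof}

\subsection{Choosing the auxiliary space}

Let $F\subset\bZ^r$ be as in Theorem \ref{ThmDyn}, with $0\in F$, and let $W$ be its rational span. We shall find finitely many spaces $U$, in each of which both $W$ and $\bQ^4$ embed, such that the sets $\mathscr{M}_r(U)$ cover $\mathscr{M}(F)$. Theorem \ref{ThmDyn} then follows from Theorem \ref{ThmMainDyn} by taking a common multiple of the resulting integers $n$. Note that the set of admissible integers is $\mathscr{M}_r(W)$.

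If $r\leq7$, take $U=\bQ^r$. From now on let $r\geq8$. If $p\geq7$, take $U=W$, in which $\bQ^4$ embeds by (Q1). If $p\leq5$ or $r=8$, take $U=\bQ^8$. Then $W$ embeds in $U$, by (Q1) in the first case, and $\mathscr{M}_r(U)$ contains every $m$ by (Q2).

There remains the case $p=6$, $r\geq9$. Diagonalize $W$ with integer coefficients, let $\delta_W$ be their product, and let $m$ be squarefree. By (Q1), $\bQ^9(m)\cong W\oplus T$ for a three-dimensional space $T$, whose determinant is $m\delta_W$ up to squares. Let $c$ be the product of those primes $\ell\mid2\delta_W$ at which $m\delta_W$ has even valuation. There are finitely many possibilities for $c$. Write $\langle c\rangle$ for the line with quadratic form $cx^2$.

The quaternary form $T\oplus\langle-c\rangle$ is indefinite. At a prime $\ell\mid2m\delta_W$ its determinant has odd valuation, so it is isotropic over $\bQ_\ell$. At any other prime, $\bQ^9(m)$ and $W$ are diagonal with unit coefficients. There $T$ has unit determinant and trivial Hasse invariant, and is itself isotropic. By the Hasse--Minkowski theorem, $T$ represents $c$. Hence the seven-dimensional space $U=W\oplus\langle c\rangle$ embeds in $\bQ^9(m)$, which shows that $m\in\mathscr{M}_r(U)$. By (Q1), $\bQ^4$ embeds in $U$. \qed

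\section{Proof of Theorem \ref{ThmComb}}\label{sec:comb}

Take $n$ from Theorem \ref{ThmDyn}, and let $E\subset\bZ^r$. Furstenberg's correspondence principle (see \cite{Fu}, or \cite[Section 6]{BF} for this form) provides a $\bZ^r$-space $(X,\mu)$ and a measurable set $B$ with $\mu(B)=d^*(E)$ such that
\[
d^*\Big(\bigcap_{v\in F'}(E-v)\Big)\geq\mu\Big(\bigcap_{v\in F'}v.B\Big)
\]
for all finite $F'\subset\bZ^r$. For every large $m\in\mathscr{M}(F)$, Theorem \ref{ThmDyn} gives a copy $F'$ of $n\sqrt m\,F$ for which the right-hand side exceeds $d^*(E)^{p+1}-\eps$. \qed

\end{document}
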